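\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{defn}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\CC{\mathcal{C}}
\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\T{\mathcal{T}}
\def\P{\mathsf{P}}
\def\gg{\mathfrak{g}}
\def\s{\sigma}
\def\vphi{\varphi}
\def\ep{\varepsilon}
\def\GL{\mathrm{GL}}
\def\id{\mathrm{Id}}

\begin{document}
\title{Rigidity of subadditive equilibrium states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when two matrix cocycles over an expanding map have a common equilibrium state. If two strongly irreducible proximal $C^r$ cocycles share an equilibrium state of their norm potentials, or have the same top Lyapunov exponent on every periodic orbit, then they are $C^r$ conjugate up to a scalar. No bunching, holonomy or domination is assumed. The proof extends Benoist's non-arithmeticity theorem from linear semigroups to $C^r$ cocycles, and also gives strict convexity of the subadditive pressure. Over two-sided subshifts we prove the same rigidity for typical cocycles under squared fiber-bunching, and show that the square is optimal.
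\end{abstract}
\maketitle

\section{Introduction}

This paper asks how much of a matrix cocycle can be recovered from its thermodynamic formalism. Let $f\colon X\to X$ be a transitive open expanding map of a compact metric space, for instance a one-sided subshift of finite type, a repeller, or an expanding map of a closed manifold. Fix a regularity class $C^r$. In general this is the H\"older class of an exponent $r\in(0,1]$. When $f$ is a smooth expanding map of a closed manifold, any $r\in(0,\infty]$ is allowed.

A cocycle $\A\in C^r(X,\GL_d(\R))$ has iterates $\A^n(x)=\A(f^{n-1}x)\cdots\A(x)$ and a \emph{norm potential} $\Phi_\A=\{\log\|\A^n\|\}_{n}$. The pressure of a subadditive potential $\Phi=\{\log\vphi_n\}_n$ satisfies
\begin{equation}\label{eq:vp}
\P(\Phi)=\sup_\mu\big(h_\mu(f)+\F(\Phi,\mu)\big),\qquad \F(\Phi,\mu)=\lim_{n\to\infty}\frac1n\int\log\vphi_n\,d\mu,
\end{equation}
where $\mu$ runs over invariant probability measures \cite{CFH}. The maximizing measures are the \emph{equilibrium states}. We write $\lambda_1(\A,p)\ge\dots\ge\lambda_d(\A,p)$ for the Lyapunov exponents of a periodic point $p$.

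Bowen's theory \cite{Bo} has two halves. A H\"older function has a single equilibrium state, and two H\"older functions have the same one exactly when they are cohomologous up to a constant. The first half has been carried over to locally constant cocycles \cite{FK,BM}, to typical fiber-bunched cocycles \cite{Pa}, and, by Butler and Park \cite{BP}, to irreducible $\GL_2(\R)$-cocycles with holonomies. Butler and Park note that the second half fails for general cocycles. Morris \cite{Mo} had asked, for locally constant cocycles, to what extent the matrices can be reconstructed from the equilibrium state. We prove the second half under the usual conditions from the theory of random matrix products.

\begin{defn}
A $C^r$ cocycle is \emph{irreducible} if it has no invariant proper nonzero subbundle of class $C^r$. It is \emph{strongly irreducible} if it has no invariant finite family of proper nonzero subspaces given locally by pointwise distinct $C^r$ subbundles. It is \emph{proximal} if, for some $p=f^np$, the matrix $\A^n(p)$ is proximal, that is, has a simple eigenvalue larger in modulus than all the others.
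\end{defn}

\begin{thmx}\label{A}
Let $\A\in C^r(X,\GL_d(\R))$ and $\B\in C^r(X,\GL_{d'}(\R))$ be strongly irreducible and proximal, and let $q>0$. The following are equivalent.
\begin{enumerate}
\item $q\Phi_\A$ and $q\Phi_\B$ have a common equilibrium state.
\item $\lambda_1(\B,p)-\lambda_1(\A,p)$ does not depend on the periodic point $p$.
\item $d=d'$, and there are $c\in\R$ and a $C^r$ map $\CC\colon X\to\GL_d(\R)/\{\pm\id\}$ with
\[\B(x)=\pm e^c\,\CC(fx)\A(x)\CC(x)^{-1}\quad\text{for all }x\in X.\]
\end{enumerate}
\end{thmx}

Thus one number per periodic orbit determines the whole cocycle. Cohomology theorems for noncommutative cocycles, such as those of \cite{Ka,Sa,KS}, start instead from equality or conjugacy of the periodic matrices.

\begin{rem}
The hypotheses place no bound on $\|\A\|\|\A^{-1}\|$. For example, let $d=2$, and suppose that one periodic matrix is proximal and another is elliptic of projective order at least three. The first permutes no finite set of three or more lines, and the second permutes no set of one or two. So $\A$ is strongly irreducible and proximal for every $r$.
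\end{rem}

Theorem \ref{A} comes from two general results. Every $C^r$ cocycle can be reduced to a real algebraic group $G$ in which it is \emph{Zariski dense} (Definition \ref{def:dense} and Lemma \ref{lem:hull}). After passing to a finite cover of $X$ and dividing by the unipotent radical, $G$ is connected and reductive. Neither operation affects the periodic Lyapunov exponents. Let $V_1,\dots,V_k$ be fundamental representations of $G$, and let $\|\cdot\|_i$ and $\rho_i$ denote the norm and the spectral radius in $V_i$. For $G=\GL_d(\R)$ these are the exterior powers, with $k=d-1$. For $t\in[0,\infty)^k$ and $\psi\in C^r(X,\R)$, put
\begin{equation}\label{eq:pot}
\Phi_{t,\psi}=\{\log\vphi_n\}_n,\qquad \vphi_n(x)=e^{S_n\psi(x)}\prod_{i=1}^k\|\A^n(x)\|_i^{t_i},
\end{equation}
where $S_n\psi$ is the Birkhoff sum.

\begin{thmx}\label{B}
Let $\A$ be a Zariski dense $C^r$ cocycle with connected reductive group $G$. For $\Phi=\Phi_{t,\psi}$ and $\Phi'=\Phi_{t',\psi'}$, the following are equivalent.
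\begin{enumerate}
\item $\Phi$ and $\Phi'$ have a common equilibrium state.
\item $\P(\frac12\Phi+\frac12\Phi')=\frac12\P(\Phi)+\frac12\P(\Phi')$.
\item $t=t'$, and $\psi-\psi'$ is $C^r$ cohomologous to a constant.
\end{enumerate}
In particular, $t\mapsto\P(\Phi_{t,\psi})$ is strictly convex on $[0,\infty)^k$.
\end{thmx}

\begin{thmx}\label{C}
Let $\A$ be as in Theorem \ref{B}. Suppose that $t\in\R^k$ and $\psi\in C^r(X,\R)$ satisfy
\begin{equation}\label{eq:rel}
\sum_{i=1}^k t_i\log\rho_i(\A^n(p))+S_n\psi(p)\in2\pi\Z\quad\text{whenever }f^np=p.
\end{equation}
Then $t=0$. In particular, the vectors $(\log\rho_i(\A^n(p)))_{i}$ generate a dense subgroup of $\R^k$.
\end{thmx}

For Zariski dense semigroups of matrices, the last assertion is a theorem of Benoist \cite{Be97,Be00}; see also \cite{BQ}. Spectral rigidity theorems for linear groups appear in \cite{DK,BCLS}. The closest earlier work in thermodynamic formalism is that of Morris and Sert \cite{MS}, who combine Benoist's theorem with the Gibbs property to study locally constant cocycles. That case of our results is within reach of their method. Rush \cite{Ru} gives a criterion for strict convexity near $t=0$ for typical cocycles. In our setting there is no semigroup of matrices to which Benoist's theorem could be applied, and the potentials need not have bounded distortion.

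For $s=m+\beta\in(0,d)$ with $m=\lfloor s\rfloor$, the \emph{singular value potential} is $\Phi^s_\A=(1-\beta)\Phi_{\wedge^m\A}+\beta\Phi_{\wedge^{m+1}\A}$. Call $\A$ \emph{full} if $d\ge2$ and every algebraic group to which it can be reduced in the class $C^r$ contains $\mathrm{SL}_d(\R)$.

\begin{cor}\label{cor:full}
Let $\A$ and $\B$ be full, of dimensions $d$ and $d'$. Assume one of the following.
\begin{enumerate}
\item $\sum_i a_i\lambda_i(\A,p)-\sum_j b_j\lambda_j(\B,p)$ is independent of $p$, where the $a_i$ are not all equal.
\item $\Phi^s_\A$ and $\Phi^{s'}_\B$ have a common equilibrium state, where $0<s<d$ and $0<s'<d'$.
\end{enumerate}
Then $d=d'$, and $\B$ is $C^r$ conjugate in $\mathrm{PGL}_d(\R)$ to $\A$ or to $(\A^\top)^{-1}$.
\end{cor}

The next corollary is a nonlinear version of the theorem of \cite{MS} on Bernoulli equilibrium states.

\begin{cor}\label{cor:conf}
Let $\A$ be irreducible and $0<s<d$. If the equilibrium state of some $\psi\in C^r(X,\R)$ is an equilibrium state of $\Phi^s_\A$, then $\A$ preserves a $C^r$ conformal structure.
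\end{cor}

For a transitive $C^{1+r}$ repeller in $\R^d$, with $r\le1$, apply this to $\A=(Df^\top)^{-1}$. Suppose that $\A$ is irreducible and preserves no $C^r$ conformal structure, and that the zero $s_0$ of $s\mapsto\P(\Phi_\A^s)$ lies in $(0,d)$. Then the Gibbs state of every $C^r$ function, including the measure of maximal entropy, has Lyapunov dimension strictly below $s_0$.

Finally, we return to the setting of \cite{BP}. Let $(\Sigma,\s)$ be a two-sided mixing subshift of finite type, with metric $d(x,y)=\theta^{\min\{|i|:\,x_i\ne y_i\}}$. Put $\kappa(\A)=\max_x\|\A(x)\|\|\A(x)^{-1}\|$. An $\alpha$-H\"older cocycle is \emph{fiber-bunched} if $\kappa(\A)\theta^\alpha<1$. Here rigidity begins at a different threshold.

\begin{thmx}\label{D}
Let $\A,\B$ be $\alpha$-H\"older cocycles over $\Sigma$, typical in the sense of Bonatti and Viana \cite{BV}, with $\kappa(\A)^2\theta^\alpha<1$ and $\kappa(\B)^2\theta^\alpha<1$. Then the conditions of Theorem \ref{A}, with $q=1$ and $\CC$ $\alpha$-H\"older, are equivalent. This is false, already for $d=d'=2$, if the exponent $2$ is replaced by any $a\in[1,2)$.
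\end{thmx}

Section \ref{sec:2} sets up the algebraic hull and collects background. Theorems \ref{C}, \ref{B} and \ref{A} are proved, in that order, in Sections \ref{sec:3}, \ref{sec:4} and \ref{sec:5}; the last of these also contains the proofs of the corollaries. Section \ref{sec:6} treats two-sided subshifts.

\section{Preliminaries}\label{sec:2}

\subsection{Expanding maps}
A reference for this subsection is \cite{PU}. There are $\delta>0$ and $\theta<1$ such that, for all $x$ and $n$, there is a unique $\theta^n$-Lipschitz inverse branch $g$ of $f^n$ on $B(f^nx,\delta)$ with $g(f^nx)=x$. We call it the branch \emph{through} $x$, and write $|g|=n$. Distinct inverse branches of $f^n$ on the same ball have disjoint images.

Transitivity is equivalent to the density of every backward orbit $\bigcup_nf^{-n}y$. We use it mostly in the following form:
\begin{equation}\label{eq:usc}
\text{if $m\colon X\to\Z$ is upper semicontinuous and $m\ge m\circ f$, then $m$ is constant.}
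\end{equation}
Indeed, any $y$ has an iterated preimage $x$ close to any given $x_0$, and then $m(y)\le m(x)\le m(x_0)$.

On manifolds, $C^r$ means $C^{m,\alpha}$, where $r=m+\alpha$ and $0<\alpha\le1$. Thus a uniform limit of a $C^r$-bounded sequence is $C^r$. By the chain rule there is $\tau<1$ such that
\begin{equation}\label{eq:contr}
\|\psi\circ g-\psi(x)\|_{C^r(D)}\le C\tau^{|g|}\|\psi\|_{C^r}
\end{equation}
whenever $g$ is an inverse branch on a small ball $D$, $x\in g(D)$, and $\psi$ is defined on a ball containing $g(D)$. For $r=\infty$, norm estimates are meant for every finite order, with the same $\tau$.

By Liv\v sic's theorem, a function $\psi\in C^r$ with zero sums over all periodic orbits equals $u\circ f-u$ for a H\"older function $u$. Locally $u(y)-u(y_0)=\sum_{j\ge1}(\psi(g_jy)-\psi(g_jy_0))$ along any chain of inverse branches, so $u\in C^r$ by \eqref{eq:contr}.

\subsection{Thermodynamic formalism}
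A H\"older function has a unique equilibrium state, and it is ergodic \cite{PU}. Our subadditive potentials have at least one, by upper semicontinuity. For a positive continuous submultiplicative sequence $\vphi_n$, put
\[Z_n(y)=\sum_{f^nx=y}\vphi_n(x),\qquad Z_n=\max_yZ_n(y),\qquad \vphi_0=1.\]
Then $Z_{n+m}(y)\le Z_nZ_m(y)$.

\begin{lem}\label{lem:Z}
$\P(\Phi)=\lim_n\frac1n\log Z_n=\inf_n\frac1n\log Z_n$.
\end{lem}
\begin{proof}
The sets $f^{-n}y$ are $(n,\ep)$-separated for a fixed $\ep>0$, so the limit is at most $\P(\Phi)$. Conversely, let $\mu$ be invariant. Since $f$ has a finite one-sided generator, $nh_\mu(f)$ is the average entropy of the conditional measures of $\mu$ on the fibers of $f^n$. Jensen's inequality gives $nh_\mu(f)+\int\log\vphi_n\,d\mu\le\log Z_n$. Now use \eqref{eq:vp}.
\end{proof}

\subsection{The algebraic hull}
An algebraic group is a Zariski closed subgroup of some $\GL_d(\R)$. Connectedness refers to the Zariski topology, and representations are real and algebraic. The construction below is a regular version of Zimmer's algebraic hull \cite{Zi}; compare \cite{FL}.

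A \emph{$G$-cocycle} is a $C^r$ principal $G$-bundle $Q\to X$ with a $C^r$ map $F\colon Q\to Q$ that covers $f$ and commutes with $G$. In local trivializations it is given by $G$-valued functions $\A(x)$. A representation $V$ of $G$ gives a vector bundle with fibers $V_x$ and linear maps $\A^n(x)\colon V_x\to V_{f^nx}$. Each point of $Q$ over $x$, called a \emph{frame}, identifies $V_x$ with $V$. Norms on the fibers are chosen continuously.

\begin{defn}\label{def:dense}
A $G$-cocycle is \emph{Zariski dense} if, for every representation $V$, every invariant $C^r$ line subbundle is \emph{constant}: all frames identify it with the same line of $V$.
\end{defn}

That line is then $G$-invariant. Taking exterior powers gives the same conclusion for subbundles of any rank. Zariski density clearly passes to quotients of $G$.

Let $H$ be $\GL_d(\R)$ or a product of two such groups. For $\A\in C^r(X,H)$ put $F(x,h)=(fx,\A(x)h)$. A \emph{reduction} of $\A$ to an algebraic subgroup $G\le H$ is an $F$-invariant $C^r$ principal $G$-subbundle $Q\subset X\times H$. By noetherianity there is a minimal such $G$, which we call a \emph{hull} of $\A$.

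\begin{lem}\label{lem:hull}
Let $Q$ be a reduction to a hull $G$, and let $G^0$ be the identity component of $G$.
\begin{enumerate}
\item The $G$-cocycle $(Q,F)$ is Zariski dense.
\item The map $\hat f$ induced on the finite cover $\hat X=Q/G^0$ is a transitive open expanding map, and $Q\to\hat X$ is a Zariski dense $G^0$-cocycle.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Reading an invariant line subbundle in frames gives a $C^r$ map $\omega\colon Q\to\mathbb P(V)$ with $\omega(uh)=h^{-1}\omega(u)$ and $\omega\circ F=\omega$. The $G$-orbit $\mathcal O_x=\omega(Q_x)$ satisfies $\mathcal O_{fx}=\mathcal O_x$. Backward orbits are dense, so $\mathcal O_y\subset\overline{\mathcal O_x}$ for all $x,y$. Orbits of algebraic actions are locally closed submanifolds, so all the $\mathcal O_x$ coincide. For a point $L$ of this orbit, $\omega^{-1}(L)$ is a reduction to the stabilizer of $L$. By minimality this stabilizer is $G$, and $\omega$ is constant.

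(2) Lift the metric locally. Only transitivity of $\hat f$ needs proof. Let $Y\subset\hat X$ be the closure of a backward orbit, so $\hat f^{-1}Y\subset Y$. Since $\hat f$ is bijective on fibers, \eqref{eq:usc} shows that the fibers $Y_x$ have constant cardinality. Hence $Y$ is an invariant subcover. The indicator functions of the sets $Y_x$ span an invariant line subbundle for the permutation representation $\R^{G/G^0}$. By (1) it is constant, so $Y=\hat X$.

Now let $V$ be a representation of $G^0$, and let $\omega\colon Q\to\mathbb P(V)$ describe an invariant line subbundle over $\hat X$. The induced representation of $G$ consists of the maps $w\colon G\to V$ with $w(hh_0)=h_0^{-1}w(h)$ for $h_0\in G^0$. Its subspaces $\{w: w(h)\in\omega(uh)\text{ for all }h\}$, for $u\in Q$, describe an invariant subbundle over $X$. By (1) they do not depend on $u$, so neither does $\omega(u)$.
\end{proof}

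By Lemma \ref{lem:Z}, lifting a potential to $\hat X$ does not change its pressure.

\subsection{Reductive groups}
Let $G$ be connected and reductive, with Lie algebra $\gg$. Let $\mathfrak a$ be a Cartan subspace of $\gg'=[\gg,\gg]$, of dimension $k$, and fix simple restricted roots. Highest weights are always restricted to $\mathfrak a$. An irreducible representation is \emph{proximal} if its highest weight space is a line. This holds exactly when some element of $G$ is proximal in it.

By Tits \cite{Ti}, there are irreducible proximal representations $V_1,\dots,V_k$ whose highest weights $\chi_i$ are positive multiples of the fundamental weights. These are our \emph{fundamental representations}. Let $\R v_i\subset V_i$ be the highest weight line and $P_i$ its stabilizer. We use the following standard facts; see \cite{Ti} and \cite[Chapter 6]{BQ}.
\begin{enumerate}
\item[(R1)] The highest weight of an irreducible representation $V$ is $\sum t_i\chi_i$ with $t_i\ge0$. There is a continuous homomorphism $\omega\colon G\to\R$ with $\log\|h\|_V=\sum t_i\log\|h\|_i+\omega(h)+O(1)$.
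\item[(R2)] There is an irreducible proximal representation $V_0$, of highest weight $\sum\chi_i$, with the following property. Every element proximal in $V_0$ is proximal in each $V_i$, and is conjugate to an element whose attracting lines are $\R v_1,\dots,\R v_k$.
\item[(R3)] For each $j$, the Lie algebras of $P_j$ and of $\bigcap_{i\ne j}P_i$ generate $\gg$.
\item[(R4)] Two irreducible proximal representations with the same highest weight are isomorphic as $\gg'$-modules, by an isomorphism that is unique up to a scalar.
\end{enumerate}

A partition of unity gives a $C^r$ function $b$ on $Q$ with $b(uh)=b(u)+\omega(h)$, and $b\circ F-b$ descends to $X$. So (R1) shows that the norm potential of an irreducible representation differs by a bounded amount from some $\Phi_{t,\psi}$, where $\sum t_i\chi_i$ is its highest weight.

\section{Proof of Theorem \ref{C}}\label{sec:3}

In this section and the next, $G$ is connected and reductive, and $\A$ is Zariski dense.

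\subsection{Zariski density along preimages}

\begin{lem}\label{lem:dense}
Let $V$ be a representation, let $\xi$ be a $C^r$ section over a nonempty open set $O$, and let $n_0\ge0$. For $y\in X$ put
\[\Omega(y)=\{\A^n(x)\xi(x): x\in O,\ n\ge n_0,\ f^nx=y\}\subset V_y.\]
In any choice of frames, the Zariski closure of $\Omega(y)$ contains the orbit $G\xi(x)$ for every $x\in O$.
\end{lem}
\begin{proof}
Fix $m$, and put $\nu(v)=(1,v,v^{\otimes2},\dots,v^{\otimes m})$. Let $U_y$ be the span of $\nu(\Omega(y))$. Each element of $\Omega(y)$ extends, along an inverse branch, to a local $C^r$ section with values in $\Omega$. So $\dim U_y$ is lower semicontinuous. Also $\A(x)U_x\subset U_{fx}$.

By \eqref{eq:usc} applied to $-\dim U$, the dimension is constant, and $U$ is an invariant $C^r$ subbundle. It is therefore constant and $G$-invariant, so it contains $\nu(G\xi(x))$ for all $x\in O$. Thus a polynomial of degree at most $m$ that vanishes on $\Omega(y)$ vanishes on $G\xi(x)$.
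\end{proof}

\subsection{Proximal periodic orbits}
Fix a small open ball $D$, with $Q$ trivialized near its closure. Let $\Gamma$ be the semigroup of inverse branches $g$ on $D$ with $|g|\ge1$ and $\overline{g(D)}\subset D$. Each $g\in\Gamma$ has a unique fixed point $p_g$. If $\overline O\subset D$ and $n_0$ is large, then every $x\in O$ with $f^nx=y\in D$ and $n\ge n_0$ equals $g(y)$ for some $g\in\Gamma$ with $|g|=n$.

For a representation $V$, define operators on $C^r(D,V)$ by
\[T_g\zeta=\A_g\cdot(\zeta\circ g),\qquad \A_g=\A^{|g|}\circ g.\]
They satisfy $T_{g\circ g'}=T_{g'}T_g$. If $r=\infty$, we let them act on the Banach space of any fixed finite order.

\begin{lem}\label{lem:spec}
Let $M=\A^{|g|}(p_g)$, acting on $V$. Then $T_g$ and $M$ have the same spectral radius $\rho(M)$, and the same spectrum on the circle of that radius. This part of the spectrum of $T_g$ is isolated. Its spectral projection vanishes on $\mathcal N=\{\zeta:\zeta(p_g)=0\}$. Its spectral subspace $R_g$ consists of $C^r$ functions, and evaluation at $p_g$ maps $R_g$ isomorphically onto the corresponding spectral subspace of $M$.
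\end{lem}
\begin{proof}
The operator $T_g$ preserves $\mathcal N$ and acts as $M$ on the quotient. The factors of $\A_{g^j}=\A_g(\A_g\circ g)\cdots(\A_g\circ g^{j-1})$ converge to $M$ in $C^r$, so $\limsup_j\|\A_{g^j}\|_{C^r}^{1/j}\le\rho(M)$. By \eqref{eq:contr}, the spectral radius of $T_g|_{\mathcal N}$ is at most $\tau^{|g|}\rho(M)<\rho(M)$. This gives the spectral assertions.

For $r=\infty$, the spaces $R_g$ of the various finite orders are nested and have the same dimension. Hence they coincide and consist of smooth functions.
\end{proof}

The next proof adapts the minimal rank argument of Goldsheid and Margulis \cite{GM} to these operators.

\begin{prop}\label{prop:lox}
There is $p=f^Np$ such that $\A^N(p)$ is proximal in $V_0$.
\end{prop}
\begin{proof}
Take $V=V_0$, and let $\T$ be the norm closure of $\{cT_g: c\in\R,\ g\in\Gamma\}$. It is a semigroup. Fix $g_0\in\Gamma$ and put $z=p_{g_0}$. Let $\T_0$ be the set of elements of $\T$ that have range in $R_{g_0}$ and kill the functions vanishing at $z$. By Lemma \ref{lem:spec}, a subsequence of $T_{g_0}^j/\|T_{g_0}^j\|$ converges to a nonzero element of $\T_0$.

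Choose $\pi\in\T_0\setminus\{0\}$ of minimal rank $m$, and write $\pi\zeta=\Xi\cdot L\zeta(z)$. Here $L\colon V\to\R^m$ is onto, and the columns of $\Xi\colon D\to\mathrm{Hom}(\R^m,V)$ are independent elements of $R_{g_0}$. In particular, $\Xi$ is $C^r$ and $\Xi(z)\ne0$.

For $T\in\T$, define the $m\times m$ matrix $[T]=L\,(T\Xi)(z)$. Then
\[\pi T\pi\zeta=\Xi\,[T]\,L\zeta(z),\qquad [T\pi T']=[T][T'].\]
So the closure $\mathcal S$ of $\{[T]:T\in\T\}$ is a semigroup invariant under scalars. For $S\in\mathcal S$, the operator $\zeta\mapsto\Xi SL\zeta(z)$ lies in $\T_0$ and has the same rank as $S$. By minimality, every nonzero element of $\mathcal S$ is invertible.

It follows that $\{S\in\mathcal S:|\det S|=1\}$ is compact. If nonempty, it is a compact subsemigroup of $\GL_m(\R)$, hence a group. So, for a suitable inner product, every $S\in\mathcal S$ satisfies $S^\top S\in\R\,\id$.

This condition is algebraic, and it holds for every $S=L(T_g\Xi)(z)$. By Lemma \ref{lem:dense}, applied to $\Xi$ near $z$, it holds for $S=Lh\Xi(z)$ for all $h\in G$. It then holds for all $h$ in the closure of $\R G$ in $\mathrm{End}(V)$. This closure contains an operator $h_0$ of rank one. By irreducibility, there are $h_1,h_2\in G$ such that $Lh_1h_0h_2\Xi(z)$ has rank one. Therefore $m=1$.

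Lemma \ref{lem:dense} and irreducibility also give $g\in\Gamma$ with $[T_g]\ne0$. Then $T_g\pi\in\T$ has rank one and the nonzero eigenvalue $[T_g]$. Having a simple isolated eigenvalue that dominates the rest of the spectrum is an open condition, so some $T_{g'}$ has this property. By Lemma \ref{lem:spec}, we may take $p=p_{g'}$.
\end{proof}

\subsection{From a periodic relation to an invariant set}

\begin{proof}[Proof of Theorem \ref{C}]
Assume \eqref{eq:rel}, and suppose that $I=\{i:t_i\ne0\}$ is nonempty. Indices $i$ below run over $I$.

\emph{Step 1: a relation along homoclinic orbits.}
We pass to a limit of periodic orbits, as in Benoist's argument for semigroups. Take $p=f^Np$ from Proposition \ref{prop:lox}. Center $D$ at $p$, and let $g_0\in\Gamma$ be the branch of $f^{-N}$ fixing $p$. By (R2), we may choose the trivialization so that $\A^N(p)$ has attracting lines $\R v_i$. Let $\mu_i$ be the corresponding eigenvalues.

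Lemma \ref{lem:spec} gives $C^r$ maps $\xi_i\colon D\to V_i$ with $\xi_i(p)=v_i$, and nonzero covectors $\ell_i$, such that $\mu_i^{-j}T_{g_0}^j$ converges in norm to $\zeta\mapsto\ell_i(\zeta(p))\xi_i$. By \eqref{eq:contr}, the function
\[u=\sum_{j\ge1}\big(S_N\psi\circ g_0^j-S_N\psi(p)\big)\]
is $C^r$ on $D$.

Let $g\in\Gamma$ satisfy $\ell_i(T_g\xi_i(p))\ne0$ for all $i$, and let $p_j$ be the fixed point of $g_0^j\circ g$. The operators $\mu_i^{-j}T_gT_{g_0}^j$ converge to a rank one operator with eigenvalue $\ell_i(T_g\xi_i(p))$. By Lemma \ref{lem:spec},
\[|\mu_i|^{-j}\rho_i\big(\A^{jN+|g|}(p_j)\big)\to|\ell_i(T_g\xi_i(p))|.\]
Since $p_j\to p$, we also have $S_{jN+|g|}\psi(p_j)-jS_N\psi(p)\to S_{|g|}\psi(gp)+u(gp)$. Subtract $j$ times the relation \eqref{eq:rel} at $p$ from the relation at $p_j$, and let $j\to\infty$. This gives
\begin{equation}\label{eq:hom}
\sum_it_i\log|\ell_i(T_g\xi_i(p))|+S_{|g|}\psi(gp)+u(gp)\in2\pi\Z.
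\end{equation}

\emph{Step 2: the set of all solutions.}
Fix an open set $O\ni p$ with $\overline O\subset D$, and a large $n_0$. A \emph{history} of $y\in X$ is a pair $\mathbf x=(x,n)$ with $x\in O$, $n\ge n_0$ and $f^nx=y$. To it we attach
\[w_i(\mathbf x)=\A^n(x)\xi_i(x)\in(V_i)_y,\qquad a(\mathbf x)=S_n\psi(x)+u(x).\]
A history continues to all nearby $y$, and $w_i$ and $a$ are then $C^r$ in $y$.

Let $\eta=(\eta_i)$ be a tuple of nonzero covectors on the spaces $(V_i)_y$. Call $\mathbf x$ \emph{transverse} to $\eta$ if $\eta_i(w_i(\mathbf x))\ne0$ for all $i$. In that case put
\[\Psi_{\mathbf x}(\eta)=\sum_it_i\log|\eta_i(w_i(\mathbf x))|+a(\mathbf x).\]
The differences $\Psi_{\mathbf x}-\Psi_{\mathbf x'}$ depend only on the class $[\eta]$ in the compact manifold $\prod_i\mathbb P((V_i)_y^*)$. Let $\E_y$ be the set of classes for which all these differences, over pairs of transverse histories, lie in $2\pi\Z$.

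The set $\E=\bigcup_y\E_y$ is closed, because transversality is an open condition. By \eqref{eq:hom}, $[\ell]\in\E_p$. Every history of $x$ extends to a history of $fx$, and this adds $\psi(x)$ to $a$. Hence
\begin{equation}\label{eq:pull}
[\eta]\in\E_{fx}\ \Longrightarrow\ [\eta\circ\A(x)]\in\E_x.
\end{equation}

\emph{Step 3: the equations are nondegenerate.}
We claim that, at every $(y,[\eta])$, the differentials in $[\eta]$ of the functions $\Psi_{\mathbf x}-\Psi_{\mathbf x'}$ have no common kernel. Suppose that $\dot\eta$ represents a vector in the common kernel. Then
\[\sum_it_i\,\frac{\dot\eta_i(w_i(\mathbf x))}{\eta_i(w_i(\mathbf x))}=c\]
for some constant $c$ and all transverse histories. Multiplying by $\prod_i\eta_i(w_i(\mathbf x))^2$ gives a polynomial identity valid for all histories. Apply Lemma \ref{lem:dense} to the section $(\xi_i)$ of $\bigoplus_i V_i$. The identity then holds with $w_i=hv_i$, for every $h\in G$.

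The function $h\mapsto\eta_i(hv_i)$ is not identically zero, since $V_i$ is irreducible. As $G$ is connected, we obtain an identity of rational functions on $G$:
\[\sum_it_iR_i=c,\qquad R_i(h)=\frac{\dot\eta_i(hv_i)}{\eta_i(hv_i)}.\]
Each $R_i$ is right invariant under $P_i$. For $j\in I$, the identity shows that $R_j$ is also right invariant under $\bigcap_{i\ne j}P_i$. By (R3), $R_j$ is constant. The orbit $Gv_j$ spans $V_j$, so $\dot\eta_j\in\R\eta_j$. This proves the claim.

\emph{Step 4: the contradiction.}
Let $(y_0,[\eta])\in\E$. By Step 3, finitely many of the differences form local coordinates at $[\eta]$. On $\E$ they take values in $2\pi\Z$, so they are constant on $\E$ near this point. They are analytic functions of $[\eta]$ and of finitely many $C^r$ functions of $y$. By the implicit function theorem, $\E$ is contained, near this point, in the graph of a $C^r$ section.

By compactness, each $\E_y$ is finite and $y\mapsto\#\E_y$ is upper semicontinuous. By \eqref{eq:pull} and \eqref{eq:usc}, $\#\E_y$ equals a constant $m$, and $m\ge1$. So $\E$ is locally a union of $m$ disjoint $C^r$ graphs, and \eqref{eq:pull} is a bijection.

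Fix $j\in I$. The polynomials $\prod_{[\eta]\in\E_y}\eta_j$ span an invariant $C^r$ line subbundle for the representation $\mathrm{Sym}^mV_j^*$. By Zariski density, $G$ preserves the line spanned by a product of nonzero linear forms on $V_j$. Being connected, $G$ preserves the kernel of each form. This is impossible, because $V_j$ is irreducible and $\dim V_j\ge2$. Hence $t=0$.

The last assertion of the theorem follows, since a proper closed subgroup of $\R^k$ is killed by a nontrivial character.
\end{proof}

\section{Proof of Theorem \ref{B}}\label{sec:4}

Fix a potential \eqref{eq:pot}, and now let $I=\{i:t_i>0\}$. As a substitute for bounded distortion, we isolate a class of good orbit segments, in the spirit of \cite{CT}. Fix finitely many trivializations of $Q$, and decrease $\delta$ so that every ball of radius $2\delta$ lies in the domain of one of them.

\subsection{Good orbit segments}
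A \emph{segment} is a pair $(x,n)$ with $n\ge0$. Its \emph{endpoint} is $f^nx$ and its \emph{weight} is $\vphi_n(x)$. Given $J\subset\{1,\dots,n\}$, the times $n-j$ with $j\in J$ cut $[0,n]$ into intervals $[a,b]$. Put
\[\Pi_i(J)=\prod_{[a,b]}\|\A^{b-a}(f^ax)\|_i,\qquad \Sigma J=\sum_{j\in J}j.\]
The interval that starts at $n-j$ has length at most $j$.

\begin{defn}
For $K\ge1$, the segment $(x,n)$ is \emph{$K$-good} if $\Pi_i(J)\le K\tau^{-\Sigma J/2}\|\A^n(x)\|_i$ for all $J$ and all $i\in I$.
\end{defn}

\begin{lem}\label{lem:good}
\begin{enumerate}
\item Let $(x,n)$ be $K$-good and let $g$ be the branch through $x$. For $i\in I$, the $C^r$ norm of $\A^n\circ g$ on $B(f^nx,\delta)$, in the representation $V_i$, is at most $CK\|\A^n(x)\|_i$.
\item If $p$ is periodic, there is $K$ such that all segments $(p,n)$ are $K$-good.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Choose a trivialization around each point of the orbit, and put $g_j=f^{n-j}\circ g$. By \eqref{eq:contr}, $\A\circ g_j=\A(f^{n-j}x)(\id+E_j)$ with $\|E_j\|_{C^r}\le C\tau^j$. Expand the product $\A^n\circ g=(\A\circ g_1)\cdots(\A\circ g_n)$. The term containing exactly the $E_j$ with $j\in J$ has norm at most $C\,\Pi_i(J)\prod_{j\in J}C\tau^j$. Summing over $J$ gives at most
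\[CK\|\A^n(x)\|_i\prod_{j\ge1}(1+C\tau^{j/2}),\]
and the infinite product converges.

(2) By the Jordan form, there are $b\ge0$ and $\lambda$ such that $\|\A^m(z)\|_i\asymp(1+m)^be^{m\lambda}$ for all $z$ in the orbit of $p$. Hence $\Pi_i(J)\le C\|\A^n(p)\|_i\prod_{j\in J}C(1+j)^b$. The products $\prod_{j\in J}C(1+j)^b\tau^{j/2}$ are bounded independently of $J$.
\end{proof}

In the next lemma only the earlier of the two segments needs to be good.

\begin{lem}\label{lem:glue}
For every $K$ there are $L$ and $c>0$ with the following property. Let $(x,n)$ be $K$-good, with branch $g$, and let $(x',n')$ be any segment. Then there are $l\le L$ and $z\in B(f^nx,\delta)$ such that $f^lz=x'$ and
\[\vphi_{n+l+n'}(gz)\ge c\,\vphi_n(x)\vphi_{n'}(x').\]
\end{lem}
\begin{proof}
Otherwise, for each $\nu\ge1$ there are segments $(x_\nu,n_\nu)$ and $(x'_\nu,n'_\nu)$ for which the statement fails with $L=\nu$ and $c=1/\nu$. We may assume that $f^{n_\nu}x_\nu\to y$ and $x_\nu'\to x'$.

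For $i\in I$, let $e_{i,\nu}$ be a unit vector most expanded by $\A^{n_\nu}(x_\nu)$, extended as a constant in a trivialization. By Lemma \ref{lem:good}, the sections
\[\xi_{i,\nu}=(\A^{n_\nu}\circ g_\nu)\,e_{i,\nu}\big/\|\A^{n_\nu}(x_\nu)\|_i\]
are $C^r$-bounded on $O=B(y,\delta/2)$. Along a subsequence they converge uniformly to $C^r$ sections $\xi_i$ with $\xi_i(y)\ne0$. Choose unit covectors $\eta_{i,\nu}$ at $x_\nu'$ with
\[\|\A^{n_\nu'}(x'_\nu)v\|\ge\|\A^{n_\nu'}(x'_\nu)\|_i\,|\eta_{i,\nu}(v)|\quad\text{for all }v.\]
We may assume that $\eta_{i,\nu}\to\eta_i$.

Since $G$ is connected and each $V_i$ is irreducible, $\prod_i\eta_i(h\xi_i(y))$ does not vanish identically on $G$. Lemma \ref{lem:dense} gives $z\in O$ and $l$ with $f^lz=x'$ and $\eta_i(\A^l(z)\xi_i(z))\ne0$ for all $i\in I$. Take $z_\nu\to z$ with $f^lz_\nu=x_\nu'$. For large $\nu$,
\[\|\A^{n_\nu+l+n'_\nu}(g_\nu z_\nu)\|_i\ge c\,\|\A^{n_\nu}(x_\nu)\|_i\|\A^{n'_\nu}(x'_\nu)\|_i\qquad(i\in I),\]
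with $c>0$ independent of $\nu$. The Birkhoff sums of $\psi$ have bounded distortion, so this is a contradiction.
\end{proof}

We say that $(gz,n+l+n')$ is obtained by \emph{gluing} the two segments. Given $l$, $n$ and the endpoint $f^nx$, the point $gz$ determines both $x$ and $x'$.

\subsection{Partition sums}

\begin{lem}\label{lem:bound}
Suppose that $\P(\Phi)=0$. Then $C^{-1}\le Z_n(y)\le C$ for all $n$ and $y$. Moreover, there are $K$ and points $y_n$ such that the $K$-good segments of length $n$ with endpoint $y_n$ have total weight at least $1/2$.
\end{lem}
\begin{proof}
Choose $y_n$ with $Z_n(y_n)=Z_n$, and let $W_n$ be the total weight of the $K$-good segments of length $n$ ending there. By Lemma \ref{lem:Z}, $Z_n\ge1$ and $Z_n$ grows subexponentially.

Let $\gamma=\min_{i\in I}t_i$. (If $I$ is empty, every segment is good, and we take $\gamma=1$.) If $(x,n)$ is not $K$-good, then for some nonempty $J$,
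\[\vphi_n(x)\le K^{-\gamma}\tau^{\gamma\Sigma J/2}\prod_{[a,b]}\vphi_{b-a}(f^ax).\]
The sum of the last product over $x\in f^{-n}y_n$ is at most $\prod_{[a,b]}Z_{b-a}$. Use the bound $Z_m\le C\tau^{-\gamma m/4}$ for every interval except the earliest. This yields
\begin{equation}\label{eq:W}
W_n\ge Z_n-K^{-\gamma}\sum_{j=1}^nb_jZ_{n-j},\qquad b_j=\sum_{\max J=j}\ \prod_{j'\in J}C\tau^{\gamma j'/4}.
\end{equation}
Here $b=\sum_jb_j\le\prod_{j\ge1}(1+C\tau^{\gamma j/4})<\infty$.

Glue the good segments counted by $W_n$ to all segments of length $m$ with endpoint $y$. We get
\begin{equation}\label{eq:sup}
c\,W_nZ_m(y)\le\sum_{l\le L}Z_{n+l+m}(y)\le CZ_{n+m}(y),
\end{equation}
with constants depending on $K$. Fix $K$ with $K^{-\gamma}b\le1/2$, and take $y=y_m$. For $0<s<1$, multiply \eqref{eq:sup} by $s^n$ and sum over $n\ge0$. By \eqref{eq:W},
\[\frac c2\,Z_m\sum_ns^nZ_n\le Cs^{-m}\sum_ns^nZ_n.\]
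The series converges. Cancelling it and letting $s\to1$ shows that $\sup_mZ_m<\infty$.

Now \eqref{eq:W} gives $W_n\ge1/2$ for all $n$, once $K$ is large enough. For this $K$, the case $m=0$ of \eqref{eq:sup} gives the lower bound on $Z_n(y)$.
\end{proof}

\subsection{Counting visits to a periodic orbit}

\begin{proof}[Proof of Theorem \ref{B}]
If (3) holds, the two potentials have the same equilibrium states, which gives (1). By \eqref{eq:vp}, (1) implies (2).

Assume (2). Adding constants to $\psi$ and $\psi'$, we may suppose that $\vphi_n$, $\vphi_n'$ and $\vphi_n^*=\sqrt{\vphi_n\vphi'_n}$ all define potentials of zero pressure. Each is of the form \eqref{eq:pot}, so the preceding lemmas apply to all three.

Fix $p=f^Np$, a multiple $m$ of $N$, and a point $y\in X$. Constants below may depend on $p$, but not on $m$ or $n$. Let $U$ be the image of $B(p,\delta)$ under the branch of $f^{-m}$ fixing $p$, and put
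\[\mathcal V_n(x)=\#\{0\le a\le n-m: f^ax\in U\}.\]

We first bound the number of visits from below, using the weights $\vphi^*$. Let $0\le j\le n-m$. Glue $(p,m)$, which is good, to each segment of length $n-m-j$ with endpoint $y$. Then glue each good segment of length $j$ with endpoint $y_j$ to the result. Let $l_2$ and $l_1$ be the respective connecting times, both at most $L$. We obtain segments of length $n+l_1+l_2$ that end at $y$ and visit $U$ at time $j+l_1$.

By Lemmas \ref{lem:glue} and \ref{lem:bound}, their weights add up to at least $c\,\vphi_m^*(p)$ for each $j$. Given $l_1$ and $l_2$, the resulting segment and the time of this visit determine all the choices made. Therefore
\begin{equation}\label{eq:low}
c\,(n-m)\vphi_m^*(p)\le\sum_{l\le2L}\ \sum_{f^{n+l}x=y}\vphi^*_{n+l}(x)\mathcal V_{n+l}(x).
\end{equation}

For an upper bound we use the weights $\vphi$. By Lemma \ref{lem:good}, $\vphi_m\le C\vphi_m(p)$ on $U$. The map $f^m$ is injective on $U$. Suppose that $a+m\le a'\le n-m$. By submultiplicativity and Lemma \ref{lem:bound}, the points of $f^{-n}y$ that visit $U$ at both times $a$ and $a'$ have total weight at most $C\vphi_m(p)^2$. There are at most $2mn$ pairs of times with $|a-a'|<m$. Hence
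\[\sum_{f^nx=y}\vphi_n(x)\mathcal V_n(x)^2\le C\big(n^2\vphi_m(p)^2+mn\big).\]

The partition sums of $\vphi'$ are bounded. By the Cauchy--Schwarz inequality, the right side of \eqref{eq:low} is at most $C(n^2\vphi_m(p)^2+mn)^{1/2}$ for large $n$. Divide by $n$ and let $n\to\infty$. We get $\vphi_m^*(p)\le C\vphi_m(p)$, that is, $\vphi_m'(p)\le C^2\vphi_m(p)$.

The same holds with $\vphi$ and $\vphi'$ interchanged. Letting $m\to\infty$ gives
\[\sum_{i=1}^k(t_i-t_i')\log\rho_i(\A^N(p))+S_N(\psi-\psi')(p)=0.\]
Since $p$ was arbitrary, Theorem \ref{C} gives $t=t'$, and Liv\v sic's theorem completes the proof of (3).

The pressure is convex by \eqref{eq:vp}, so strict convexity follows from the implication (2)$\Rightarrow$(3).
\end{proof}

\section{Proof of Theorem \ref{A}}\label{sec:5}

\begin{proof}[Proof of Theorem \ref{A}]
Clearly (3) implies (1) and (2). Assume (1) or (2). Let $Q$ be a reduction of $(\A,\B)$ to a hull $G\le\GL_d(\R)\times\GL_{d'}(\R)$, and pass to the cover $\hat X$ of Lemma \ref{lem:hull}.

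The group $G^0$ acts irreducibly on $\R^d$ and on $\R^{d'}$. Otherwise, the finitely many $G$-translates of a $G^0$-invariant subspace would contradict strong irreducibility. So $G^0$ has a faithful semisimple representation, and is reductive. A power of each periodic matrix is conjugate to an element of $G^0$, so both representations are proximal.

By (R1), $\Phi_\A$ and $\Phi_\B$ agree on $\hat X$, up to bounded errors, with potentials $\Phi_{t,\psi}$ and $\Phi_{t',\psi'}$. Here $t$ and $t'$ record the two highest weights. In case (1), the pressure identity of Theorem \ref{B}(2) holds for $q\Phi_\A$ and $q\Phi_\B$ on $X$, hence on $\hat X$. So $t=t'$, and $\psi-\psi'$ is cohomologous to a constant; in particular (2) holds. In case (2), Theorem \ref{C} gives $t=t'$.

By (R4), there is an isomorphism of $\gg'$-modules $\CC_0\colon\R^d\to\R^{d'}$, unique up to a scalar. The group $G$ normalizes $\gg'$, so $h_2\CC_0h_1^{-1}\in\R\CC_0$ for all $(h_1,h_2)\in G$. For $(x,u_1,u_2)\in Q$, let $\CC(x)$ be the multiple of $u_2\CC_0u_1^{-1}$ with determinant of modulus one. It is well defined up to sign and is $C^r$ in $x$. Invariance of $Q$ gives
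\[\B(x)=\pm e^{a(x)}\CC(fx)\A(x)\CC(x)^{-1}\]
with $a\in C^r(X,\R)$. By (2), $a$ has the same average $c$ on all periodic orbits. So $a=c+u\circ f-u$ with $u\in C^r$. Replacing $\CC$ by $e^u\CC$ gives (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:full}]
Take $G$ as above. Again $G^0$ is reductive, and now $\gg'$ projects onto both $\mathfrak{sl}_d(\R)$ and $\mathfrak{sl}_{d'}(\R)$. These algebras are simple, so $\gg'$ is either their sum or the graph of an isomorphism.

In the first case, the exterior powers of $\R^d$ and of $\R^{d'}$ together form a system of fundamental representations. Then (1) contradicts Theorem \ref{C}, and (2) contradicts Theorem \ref{B}.

In the second case $d=d'$, and the isomorphism is $Y\mapsto\CC_0Y\CC_0^{-1}$ or $Y\mapsto-\CC_0Y^\top\CC_0^{-1}$. After replacing $\A$ by $(\A^\top)^{-1}$ if necessary, the two $\gg'$-modules are isomorphic. The projective conjugacy is then constructed as in the preceding proof.
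\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:conf}]
A hull $G$ of $\A$ acts irreducibly on $\R^d$. By Clifford's theorem, $\R^d=\bigoplus_aE_a$, where the $E_a$ are irreducible under $G^0$ and are $G$-translates of one another. In particular $G^0$ is reductive. The $E_a$ define invariant subbundles over $\hat X$.

Let $\hat\mu$ be the equilibrium state of the lift of $\psi$. By uniqueness, it is invariant under deck transformations. Finite covers preserve entropy and pressure, so $\hat\mu$ projects to the equilibrium state of $\psi$, and is an equilibrium state of the lifted $\Phi^s_\A$. Let $\lambda_1\ge\dots\ge\lambda_d$ be its Lyapunov exponents, and let $\bar\lambda$ be their mean. By deck invariance, the mean exponent of each $E_a$ is also $\bar\lambda$.

Write $s=m+\beta$. Decompose $\wedge^m\R^d$ and $\wedge^{m+1}\R^d$ into irreducible $G^0$-modules, each contained in a space $\bigotimes_a\wedge^{m_a}E_a$. Up to a bounded error, $\Phi^s_\A$ is the maximum of the finitely many potentials
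\[(1-\beta)\log\|\A^n\|_W+\beta\log\|\A^n\|_{W'},\]
where $W$ and $W'$ run over the summands of the two exterior powers. By ergodicity, one of these has the same value of $\F(\cdot,\hat\mu)$ as $\Phi^s_\A$. Hence $\hat\mu$ is an equilibrium state for it.

Compare this potential with $\Phi_{0,\psi}$. Theorem \ref{B} shows that $W$ has highest weight zero, and so does $W'$ if $\beta>0$. The split center of $G^0$ acts by scalars on each $E_a$. By the Cartan decomposition,
\[\|h\|_W\asymp\prod_a|\det (h|_{E_a})|^{m_a/\dim E_a}.\]
So $W$ has top exponent $m\bar\lambda$, and likewise $W'$ has top exponent $(m+1)\bar\lambda$ if $\beta>0$. Therefore $\lambda_1+\dots+\lambda_m+\beta\lambda_{m+1}=s\bar\lambda$. Since $0<s<d$, all the exponents are equal.

For small $\ep>0$, the potential
\[\ep\log\|\A^n\|_{E_a}+\tfrac{s-\ep}d\log|\det\A^n|\]
is at most $\Phi^s_\A+O(1)$, and both have the value $s\bar\lambda$ at $\hat\mu$. So $\hat\mu$ is an equilibrium state for it. By Theorem \ref{B}, $E_a$ has highest weight zero, so $G^0$ acts on $E_a$ by similarities. The corresponding subbundle therefore carries a $C^r$ metric that $\A$ multiplies by a factor $e^{\psi_a}$.

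By Theorem \ref{B} again, the functions $\psi_a$ are mutually cohomologous up to constants. The constants vanish, because $\int\psi_a\,d\hat\mu=\bar\lambda$. After rescaling, the orthogonal sum of these metrics is an invariant conformal structure over $\hat X$. Normalize it to have unit volume, so that $\A$ multiplies it by $|\det\A|^{1/d}$. Summing these inner products over the sheets of the cover gives an invariant $C^r$ conformal structure over $X$.
\end{proof}

\section{Application to cocycles over two-sided subshifts}\label{sec:6}

A fiber-bunched cocycle over $\Sigma$ is conjugate to a one-sided cocycle, but the conjugacy lowers the H\"older exponent. To reach the optimal threshold, we run a linear version of the argument of Section \ref{sec:3} directly on $\Sigma$.

A fiber-bunched cocycle has canonical stable and unstable holonomies $H^{s/u}_{x,y}$. They are continuous, equivariant, and compose along leaves. On local leaves, $\|H^{s/u}_{x,y}-\id\|\le Cd(x,y)^\alpha$. We use the following facts about a typical cocycle $\A$.
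\begin{enumerate}
\item[(T1)] By definition, some periodic matrix has eigenvalues of distinct moduli. At that periodic point $p'$ there is a homoclinic loop $H^s_{z,p'}H^u_{p',z}$ whose entries in the eigenbasis are all nonzero.
\item[(T2)] The measure of maximal entropy has simple Lyapunov spectrum \cite{BV}.
\item[(T3)] $\Phi_\A$ has a unique equilibrium state, and it gives the cylinder $[x_0\dots x_{n-1}]$ measure comparable to $e^{-n\P(\Phi_\A)}\|\A^n(x)\|$ \cite{Pa,Fe}.
\end{enumerate}
We also use Kalinin's theorem \cite{Ka}: for a H\"older cocycle, the Lyapunov exponents of an ergodic measure are limits of the exponents of periodic orbits.

\begin{proof}[Proof of Theorem \ref{D}]
Clearly (3) implies (1). Applying (T3) at periodic points shows that (1) implies (2). Assume (2), and rescale $\B$ so that the top periodic exponents agree.

Apply (T2) and Kalinin's theorem to $\A\oplus e^b\B$, with $b$ large enough to separate the two spectra. This gives a periodic point $p$ at which both cocycles are proximal. Pass to a power $\s^N$ that fixes $p$ and the two periodic points from (T1), and recode so that $p=\dots000\dots$. This preserves the holonomies and the bunching hypothesis. We undo the passage to $\s^N$ in Step 3.

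\emph{Step 1: the holonomy group.}
We work with the cocycle $\mathcal D=\A\oplus\B$. A \emph{loop} is a word $w$ beginning with $0$ such that $w0$ is admissible. Let $z_w$ be the point that reads $w$ from position $0$ and has zeros elsewhere. With $n=|w|$, put
\[\gamma(w)=H^s_{\s^nz_w,p}\,\mathcal D^n(z_w)\,H^u_{p,z_w},\qquad M=\gamma(0)=\mathcal D(p).\]
Then $\gamma(w0)=M\gamma(w)$ and $\gamma(0w)=\gamma(w)M$. The group $\G$ generated by the $\gamma(w)$ contains every homoclinic loop $H^s_{z,p}H^u_{p,z}$.

We recall a standard extension argument; compare \cite[Lemma 4.1]{BP}. Suppose that $\G$ fixes a point $\zeta$ of a manifold on which $\GL_d(\R)\times\GL_{d'}(\R)$ acts smoothly. For homoclinic $z$ put $\zeta(z)=H^s_{p,z}\zeta=H^u_{p,z}\zeta$. Two homoclinic points with the same zeroth symbol are joined, through a third, by one local stable and one local unstable holonomy. So $\zeta(\cdot)$ has relatively compact range and is $\alpha$-H\"older. It extends to a section over $\Sigma$ that is invariant under the cocycle and the holonomies.

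It follows that every finite index subgroup of $\G$ is irreducible on $\R^d$ and on $\R^{d'}$. Otherwise $\G$ preserves a finite set of proper nonzero subspaces of one factor, and this set extends over $\Sigma$. At the point $p'$ of (T1), these subspaces are sums of eigenlines and are permuted by the homoclinic loop. This contradicts (T1).

We need two shadowing formulas. First, for loops $w$ and $w'$,
\begin{equation}\label{eq:concat}
\gamma(w0^{2m}w')=\gamma(w')M^mRM^m\gamma(w),\qquad\|R-\id\|\le C\theta^{\alpha m}.
\end{equation}
Indeed, put $x=\s^{|w|+m}z_{w0^{2m}w'}$, $x^-=\s^{|w|+m}z_w$ and $x^+=z_{0^mw'}$. Equivariance gives the formula with
\[R=H^u_{x^+,p}H^s_{x,x^+}H^u_{x^-,x}H^s_{p,x^-},\]
and all these points lie within $\theta^m$ of $p$.

Second, let $p_m$ be the periodic point obtained by repeating $0^mw0^m$. Compare its orbit with that of $z_{0^mw0^m}$, through the point that has the past of the first and the future of the second. This gives
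\begin{equation}\label{eq:close}
\mathcal D^{|w|+2m}(p_m)=R_mM^m\gamma(w)M^mR'_m,\qquad R_m,R_m'\to\id.
\end{equation}

\emph{Step 2: an invariant union of subspaces.}
Let $v_\A,\ell_\A$ be dominant right and left eigenvectors of $\A(p)$, with $\ell_\A(v_\A)=1$. Define $v_\B,\ell_\B$ likewise, and put $v=(v_\A,v_\B)$. The two blocks of $M$ have the same spectral radius, and so do the two blocks of \eqref{eq:close}. Letting $m\to\infty$ shows that the set
\[\Omega=\{\gamma(w)v: w\text{ a loop}\}\]
lies in the union of the two hyperplanes $\{\ell_\A=\pm\ell_\B\}$ of $\R^d\oplus\R^{d'}$.

Let $Y$ be the smallest finite union of linear subspaces containing $\Omega$. Call its maximal subspaces \emph{components}. By noetherianity, an invertible linear map that sends $Y$ into $Y$ permutes the components. In particular $M$ does, since $M\Omega\subset\Omega$. We claim that every $\gamma(w')$ does as well.

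Fix a component $W$. Let $m$ run over multiples of the order of the permutation induced by $M$, and fix a nonprincipal ultrafilter on these integers. For each element $\gamma(w)v$ of $\Omega\cap W$, some component contains $\gamma(w0^{2m}w')v$ for almost all $m$ in the sense of the ultrafilter. This sorts $\Omega\cap W$ into finitely many classes. By minimality of $Y$, one class spans $W$.

By \eqref{eq:concat}, we obtain a basis $(e_j)$ of $W$, a component $W'$, and arbitrarily large $m$ such that
\[M^mR_{m,j}M^me_j\in\gamma(w')^{-1}W'\quad\text{for all }j,\qquad\|R_{m,j}-\id\|\le C\theta^{\alpha m}.\]
Given $e\in W$, write $M^{-2m}e=\sum_jc_je_j$, where $|c_j|\le C\|M^{-m}\|^2$. The subspace $\gamma(w')^{-1}W'$ contains
\[\sum_jc_jM^mR_{m,j}M^me_j=e+O\big(\|M^m\|^2\|M^{-m}\|^2\theta^{\alpha m}\big).\]
The blocks of $M$ have equal spectral radii, so $\rho(M)\rho(M^{-1})\le\max(\kappa(\A),\kappa(\B))$. By squared bunching, the error tends to zero. Hence $\gamma(w')W\subset W'$, which proves the claim.

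\emph{Step 3: the conjugacy.}
Let $\G_0$ be the normal finite index subgroup of $\G$ that fixes every component. Let $W$ be a component containing $Mv$. It has nonzero projection to both factors. It contains neither factor, because it lies in one of the two hyperplanes. Since $\G_0$ is irreducible on both factors, $W$ is the graph of an isomorphism $\CC_0\colon\R^d\to\R^{d'}$ intertwining $\G_0$.

Every finite index subgroup of $\G$ is irreducible and contains a proximal element, so its intertwiners form at most a line. Hence $\G$ acts on $\R\CC_0$ through a real character of finite order, and so fixes $\pm\CC_0$. The extension argument gives a holonomy invariant $\alpha$-H\"older map $\CC\colon\Sigma\to\GL_d(\R)/\{\pm\id\}$ that conjugates the $N$-th iterates of the original cocycles.

Return to the original shift, and put $\CC'(x)=\B(x)^{-1}\CC(\s x)\A(x)$. This map has the same invariance properties as $\CC$. So $\CC'(p)$ intertwines a finite index subgroup of $\G$, and $\CC'(p)=\pm b\,\CC(p)$ for some $b>0$. By holonomy invariance, $\CC'=\pm b\,\CC$ everywhere. Iterating $N$ times gives $b^N=1$, and (3) follows.

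\emph{Step 4: optimality.}
Let $1\le a<2$, and choose $\kappa$ with $\theta^{-\alpha/2}<\kappa<\theta^{-\alpha/a}$. On the full shift on two symbols, take cocycles $\A,\A'$ that depend only on $x_0$ and have values very close to $\mathrm{diag}(\kappa,1)$. For each of them, let the first value be diagonal and let the second have no zero entry. Both cocycles are then typical, with $\kappa(\cdot)^a\theta^\alpha<1$. Arrange that the two diagonal values have different ratios of eigenvalues.

The projective action of $\A$ contracts a neighborhood of the first axis at a rate smaller than $\theta^{\alpha/2}$. So there is an invariant line field $e(x)$ near this axis that depends only on the past. The function $\psi(x)=\log\|\A(x)|_{e(x)}\|$ satisfies $\F(\Phi_\A,\mu)=\int\psi\,d\mu$ for every invariant $\mu$. Telescoping gives $\psi=\sum_{n\ge0}\psi_n$, where $\psi_n$ depends only on $x_{-2n},\dots,x_0$ and $|\psi_n|\le C\theta^{\alpha n}$.

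The function $\tilde\psi=\sum_n\psi_n\circ\s^n$ is $\alpha$-H\"older, because its $n$-th term depends only on $x_{-n},\dots,x_n$. It has the same integral as $\psi$ for every invariant measure. Define $\tilde\psi'$ from $\A'$ in the same way, and put $\B=e^{\tilde\psi-\tilde\psi'}\A'$.

Then $\B$ is $\alpha$-H\"older and typical, and $\kappa(\B)=\kappa(\A')$. The cocycles $\A$ and $\B$ have the same top exponent for every invariant measure, so (1) and (2) hold. Condition (3) fails, because the ratios of eigenvalues at a fixed point differ.
\end{proof}

\end{document}
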